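\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{Ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\res}{\operatorname{res}}

\title[Minimal surfaces in $\R^4$ with two planar ends]{Minimal surfaces in $\R^4$ with two planar ends:\\ Nonorientable examples of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct complete embedded nonorientable minimal surfaces in $\R^4$ of every genus, with finite total curvature and exactly two embedded planar ends. Thus two planar ends do not characterize the family of the Lagrangian catenoid, and they impose no bound on the topology. As the genus tends to infinity, the surfaces converge to two planes meeting along a line, and Scherk's singly periodic surface arises as a blow-up limit. A second blow-up limit is a nonperiodic embedded minimal surface with infinite genus and density two at infinity.
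\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Schoen \cite{Sch}, the catenoid is the only connected complete minimal surface in $\R^3$ with finite total curvature and two embedded ends. With three ends every genus occurs, as the Costa--Hoffman--Meeks surfaces show. For large genus these surfaces resemble a catenoid and a plane joined by Scherk's singly periodic surface \cite{HM}. It is natural to ask how many ends are needed in higher codimension before the topology becomes unbounded.

In $\R^4$ the role of the catenoid is played by the Lagrangian catenoid $\{zw=1\}\subset\C^2$. It has two embedded planar ends, and by the classification of Hoffman and Osserman \cite{HO}, the minimal annuli with such ends are the conics $\mathcal{DC}_a=\{(z,az+1/z)\}$, up to similarity. Lee \cite{JL} asked whether two embedded planar ends are compatible with positive genus. Working with orientable surfaces, he excluded genus one (see also \cite{LS}) and a class of hyperelliptic surfaces. Lee and Yeon \cite{LY1,LY2} then studied three planar ends parallel to those of the union of the Lagrangian catenoid and its waist plane. They proved that no oriented embedded example of genus $g\geq2$ has $4(g+1)$ or more symmetries.

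In this paper we show that two planar ends already allow unbounded topology if orientability is not imposed. In fact, every nonorientable genus occurs.

\begin{mainthm}\label{T1}
For every integer $k\geq1$ and every $\theta\in(0,\frac\pi2)$, there is a complete embedded minimal surface $S_{k,\theta}\subset\R^4$ with two embedded planar ends and total curvature $-2\pi(k+2)$, which is diffeomorphic to the connected sum of $k$ projective planes with two points removed. Its asymptotic planes are
\[
P_\pm=\R(\cos\alpha,\pm\sin\alpha,0,0)\oplus\R(0,0,\cos\theta,\pm\sin\theta)
\]
for some $\alpha=\alpha(k,\theta)\in(0,\frac\pi2)$. For each $k$, these surfaces represent uncountably many similarity classes.
\end{mainthm}

Complete minimal punctured projective planes in $\R^N$ were studied by Oliveira \cite{Ol}, and the case $k=1$ is elementary (Example \ref{examples}). To our knowledge, no example with two planar ends and $k\geq2$ was known in any codimension. The closest earlier work is that of Karpukhin, Kusner, McGrath and Stern \cite{KKMS}, who embedded every closed nonorientable surface minimally in $\mathbb S^4$ with area below $8\pi$. They also obtained a singly periodic surface in $\R^4$, which they describe as apparently the first complete embedded nonorientable minimal surface there without a continuous symmetry group. Theorem \ref{T1} gives such surfaces with finite total curvature, in every genus, and with the least area growth possible for a nonflat surface.

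The surfaces $S_{k,\theta}$ are desingularizations, in the same sense as the Costa--Hoffman--Meeks surfaces. Set
\[
h=h(\theta):=-\cos^2\theta\,\log\cos\theta-\sin^2\theta\,\log\sin\theta .
\]

\begin{mainthm}\label{T2}
Fix $\theta$ and let $k\to\infty$. Then $k\sin^2\alpha(k,\theta)\to16h/\pi^2$, and $S_{k,\theta}$ converges to the two planes $\{x_2=0,\ x_4=\pm x_3\tan\theta\}$, smoothly away from the $x_1$-axis. Moreover, there are points $p_k$ on this axis such that $\frac{\pi k}{4}(S_{k,\theta}-p_k)$ converges smoothly, with multiplicity one, to the Scherk surface
\begin{equation}\label{scherk}
x_2=0,\qquad \cos^2\theta\,\cosh\frac{2x_3}{\cos\theta}-\sin^2\theta\,\cosh\frac{2x_4}{\sin\theta}=\cos2x_1 .
\end{equation}
\end{mainthm}

Meeks conjectured that the catenoid and the Scherk surfaces are the only connected properly embedded minimal surfaces in $\R^3$ with density two at infinity. Meeks and Wolf \cite{MW} proved this for surfaces with infinite symmetry group, and a recent preprint of Bi \cite{Bi} treats the general case. Thus in $\R^3$ a surface of density two is either an annulus or periodic. In $\R^4$ this alternative fails for finite topology by Theorem \ref{T1}, and it also fails for infinite topology.

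\begin{mainthm}\label{T3}
There is a connected, properly embedded, nonorientable minimal surface in $\R^4$ with density two at infinity, infinite genus and one end, all of whose symmetries have a fixed point in $\R^4$. In particular, it is not invariant under any translation or screw motion.
\end{mainthm}

The proof of Theorem \ref{T1} uses Weierstrass data that depend on a partition of $(-1,1)$ into $k+1$ intervals. The real periods vanish for every partition, and it is conformality that has to be arranged. As in the Douglas--Courant solution of the Plateau problem, conformality is the Euler--Lagrange equation of a function of the conformal structure. We show that the minimum of this function is attained at a nondegenerate partition. Adding handles through an extremal problem for real branch points goes back to Weber and Wolf \cite{WW}, who use a different function. We do not address orientable surfaces with two ends, or the removal of the symmetry hypothesis in \cite{LY2}.

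Section \ref{pre} introduces the harmonic functions that will serve as coordinates. In Section \ref{partition} we solve the extremal problem, and in Section \ref{exist} we prove Theorem \ref{T1} and give an application to Willmore surfaces. Theorems \ref{T2} and \ref{T3} are proved in Sections \ref{limit} and \ref{infinite}.

\section{Preliminaries}\label{pre}

\subsection{Planar ends and density}
Following \cite{JL}, an end of a minimal surface is an \textbf{embedded planar end} if, outside a compact set, it is a graph over a plane to which it is asymptotic. For a properly embedded minimal surface $S$ without boundary, the monotonicity formula states that $\operatorname{Area}(S\cap B_r(p))/\pi r^2$ is nondecreasing in $r$. Its limit is independent of $p$ and is called the \textbf{density at infinity}. If all ends are embedded and planar, it equals the number of ends.

\subsection{Harmonic functions on slit domains}
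Write $z=x+iy$ and $\HH=\{y>0\}$. Boundary values on $\R$ are always taken from $\HH$. A set $E\subset(-1,1)$ is \textbf{admissible} if it is a finite, possibly empty, union of open intervals with pairwise disjoint closures. The functions in the next lemma are the classical comb maps; see \cite{EY}.

\begin{lemma}\label{comb}
For each admissible $E$ there is a holomorphic function $f_E$ on $\C\setminus\overline E$, with $f_E(\bar z)=\overline{f_E(z)}$, such that $M_E:=\Im f_E$ extends continuously from $\HH$ to $\overline\HH$ and the following hold.
\begin{itemize}
\item[(1)] $M_E=0$ on $\R\setminus E$, while $M_E>0$ and $\partial_yM_E=0$ on $E$.
\item[(2)] $(f_E')^2$ is rational, with a simple pole at each endpoint of $E$ and no other poles.
\item[(3)] $M_E\geq y$ and $\partial_yM_E>0$ in $\HH$. If $E\subset E'$, then $M_E\leq M_{E'}$.
\item[(4)] With $T(E):=\int_EM_E\,dx$, we have $f_E(z)=z-\frac{T(E)}{\pi z}+O(z^{-2})$ at infinity.
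\end{itemize}
\end{lemma}

\begin{proof}
Let $(a_i,b_i)$, $1\leq i\leq n$, be the components of $E$, and let $R(z)=\prod_i(z-a_i)(z-b_i)$. A real polynomial $P$ satisfying
\begin{equation}\label{periods}
\int_{a_i}^{b_i}\frac{P}{\sqrt{|R|}}\,dx=0,\qquad 1\leq i\leq n,
\end{equation}
has a zero in each $(a_i,b_i)$. Hence \eqref{periods} has no nonzero solution of degree less than $n$, and therefore exactly one monic solution $P$ of degree $n$. This $P$ depends smoothly on the endpoints and vanishes at none of them.

Choose $\sqrt R\sim z^n$ on $\C\setminus\overline E$. By \eqref{periods}, $P/\sqrt R$ has a single-valued primitive $f_E=z+O(1/z)$, and (2) holds. The derivative $f_E'$ is real on $\R\setminus\overline E$ and purely imaginary on $E$. Together with \eqref{periods}, this gives $M_E=0$ on $\R\setminus E$ and $\partial_yM_E=0$ on $E$.

Extend $M_E$ to $\C$ as an even function of $y$. It is then harmonic outside $\R\setminus E$, and $M_E-|y|\to0$ at infinity. The maximum principle shows that $M_E>0$ outside $\R\setminus E$ and that $M_E\leq M_{E'}$. In $\HH$, the function $M_E-y$ is the Poisson integral of $M_E|_\R$, which gives $M_E\geq y$ and (4). Finally, $\partial_yM_E=\Re f_E'$ tends to $1$ at infinity, is $O(|z-e|^{-1/2})$ at each endpoint $e$, and is nonnegative on the rest of $\R$. It is positive in $\HH$ by the Phragm\'en--Lindel\"of principle.
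\end{proof}

We keep the even extension of $M_E$, and write $v_E:=M_E-y$ on $\overline\HH$. For $E=(-1,1)$ we have $f_E=\sqrt{z^2-1}$ and $T(E)=\frac\pi2$; throughout, this square root is the branch asymptotic to $z$. More generally, $T(I)=\pi|I|^2/8$ for an interval $I$.

\subsection{The functional $T$}
Let $D(u,w)=\int_\HH\nabla u\cdot\nabla w$ and $D(u)=D(u,u)$.

\begin{lemma}\label{energy}
Let $E$ be admissible.
\begin{itemize}
\item[(1)] If $w$ is continuous on $\overline\HH$, has compact support and finite energy, and vanishes on $\R\setminus E$, then $T(E)\geq2\int_\R w\,dx-D(w)$.
\item[(2)] If $E\subset E'$ and $E'$ is admissible, then $T(E')-T(E)=\int_{E'\setminus E}M_{E'}\,\partial_yM_E\,dx$.
\item[(3)] $T(E)$ is a smooth function of the endpoints of $E$, and $\partial T/\partial e=\pi\res_e(f_E')^2$ for each endpoint $e$. This derivative is positive at right endpoints and negative at left endpoints.
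\end{itemize}
\end{lemma}

\begin{proof}
The gradient of $v_E$ is $O(|z-e|^{-1/2})$ at the endpoints and $O(|z|^{-2})$ at infinity. Green's formula therefore gives
\begin{equation}\label{green}
D(v_E,w)=\int_\R w\,(1-\partial_yM_E)\,dx
\end{equation}
for $w$ as in (1), and for $w=v_{E'}$ with any admissible $E'$. If $w$ vanishes on $\R\setminus E$, the right-hand side is $\int_\R w\,dx$. Thus $D(v_E)=T(E)$, and (1) is the inequality $D(v_E-w)\geq0$. If $E\subset E'$, the same observation gives $D(v_{E'},v_E)=T(E)$. Comparing this with \eqref{green} for $w=v_{E'}$ proves (2).

Smoothness follows from Lemma \ref{comb}(4) and the smooth dependence of $P$ on the endpoints. Let $e$ be a right endpoint, so that $\rho:=\res_e(f_E')^2>0$, and let $E'=E\cup[e,e+\delta)$. As $\delta\to0$, we have, uniformly on $(e,e+\delta)$,
\[
\partial_yM_E=\frac{\sqrt\rho+o(1)}{\sqrt{x-e}},\qquad M_{E'}=(2\sqrt\rho+o(1))\sqrt{e+\delta-x}.
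\]
By (2), $T(E')-T(E)=(\pi\rho+o(1))\delta$. Left endpoints are handled by the reflection $x\mapsto-x$.
\end{proof}

\section{An Optimal Partition Problem}\label{partition}

Fix $k\geq1$ and $\theta\in(0,\frac\pi2)$, and write $c=\cos\theta$ and $s=\sin\theta$. Let
\[
\Delta_k:=\{t=(t_1,\dots,t_k)\ |\ -1=t_0\leq t_1\leq\dots\leq t_k\leq t_{k+1}=1\}.
\]
For $t\in\Delta_k$, let $A(t)$ be the interior of the union of the intervals $[t_j,t_{j+1}]$ with $j$ even, and define $B(t)$ in the same way with $j$ odd. These sets are admissible and disjoint, and they cover $(-1,1)$ up to finitely many points. We minimize
\[
F(t):=c^2\,T(A(t))+s^2\,T(B(t)).
\]

\begin{lemma}\label{continuous}
The function $F$ is continuous on $\Delta_k$.
\end{lemma}

\begin{proof}
Let $t^m\to t$ and $M_m=M_{A(t^m)}$. We have $|y|\leq M_m\leq M_{(-1,1)}$. On a small disk about any point other than $t_0,\dots,t_{k+1}$, either $M_m$ or its odd extension from $\HH$ is harmonic for all large $m$. Hence every subsequence has a further subsequence converging locally uniformly away from these points. The limit differs from $M_{A(t)}$ by a bounded function that tends to zero at infinity and, apart from finitely many points, vanishes on $\R\setminus A(t)$ and is harmonic elsewhere. Such a function is zero by the maximum principle. Dominated convergence gives $T(A(t^m))\to T(A(t))$, and the same argument applies to $B$.
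\end{proof}

\begin{lemma}\label{interior}
The function $F$ does not attain its minimum on $\partial\Delta_k$.
\end{lemma}

\begin{proof}
Let $t\in\partial\Delta_k$. The components of $A(t)$ and $B(t)$ alternate, and there are at most $k$ of them in total. For small $\delta>0$, let $J=(-1,-1+\delta)$ if the first component belongs to $B(t)$, and let $J=(1-\delta,1)$ otherwise. Let $E$ be the one of the two sets that contains $J$, and let $E'$ be the other. Replace $E$ by $E\setminus\overline J$ and $E'$ by $E'\cup J$. The new partition has at most $k+1$ intervals and begins with an interval of $A$, so it again comes from a point of $\Delta_k$.

By Lemma \ref{energy}(3), $T(E)-T(E\setminus\overline J)\geq c_0\delta$ for some $c_0>0$ independent of $\delta$. On the other hand, $J$ stays at a positive distance from $E'$, so $\partial_yM_{E'}$ is bounded on $J$. Moreover, $M_{E'\cup J}\leq\sqrt{1-x^2}\leq\sqrt{2\delta}$ there. Lemma \ref{energy}(2) gives $T(E'\cup J)-T(E')=O(\delta^{3/2})$. Hence $F$ strictly decreases when $\delta$ is small.
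\end{proof}

From now on, $t$ denotes a minimizer of $F$, and $A=A(t)$, $B=B(t)$. By the two lemmas, $t$ exists and $-1<t_1<\dots<t_k<1$. By Lemma \ref{energy}, both $T(A)$ and $T(B)$ lie in $(0,\frac\pi2)$. We may therefore define $\alpha\in(0,\frac\pi2)$ by
\begin{equation}\label{alpha}
\sin^2\alpha=\frac2\pi F_k,\qquad F_k:=\min_{\Delta_k}F.
\end{equation}

\begin{prop}\label{identity}
We have
\[
c^2(f_A')^2+s^2(f_B')^2=1+\frac{\sin^2\alpha}{z^2-1}.
\]
\end{prop}

\begin{proof}
The left-hand side $Q$ is rational, with at most simple poles at $t_0,\dots,t_{k+1}$. For $1\leq j\leq k$, Lemma \ref{energy}(3) gives $\pi\res_{t_j}Q=\partial F/\partial t_j=0$. Thus $(z^2-1)(Q-1)$ is a polynomial. By Lemma \ref{comb}(4), it tends to $2F_k/\pi$ at infinity.
\end{proof}

\section{Existence for Every Genus}\label{exist}

\subsection{The underlying surface}
Let $C=(\R\setminus[-1,1])\cup\{\infty\}$. We regard the closed disk $\overline\HH\cup\{\infty\}$ as a polygon with the $k+2$ vertices $t_0,\dots,t_{k+1}$, whose edges are $C$ and the components of $A$ and $B$. Let $\Gamma\simeq\mathbb Z_2\times\mathbb Z_2$ be the subgroup of $SO(4)$ consisting of the identity and
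\[
\gamma_A=\operatorname{diag}(1,-1,1,-1),\quad\gamma_B=\operatorname{diag}(1,-1,-1,1),\quad\gamma_C=\operatorname{diag}(1,1,-1,-1).
\]
Define $\Sigma$ as the quotient of $(\overline\HH\cup\{\infty\})\times\Gamma$ by the identifications
\[
(z,\gamma)\sim(z,\gamma\gamma_E)\qquad\text{for }z\in\overline E,\quad E\in\{A,B,C\}.
\]
This is a small cover of the polygon in the sense of \cite{DJ}. Two copies of the polygon meet along each edge, and all four meet at each vertex. Thus $\Sigma$ is a closed connected surface. It has a conformal structure, with charts obtained by reflection from $z$ along the edges, from $\sqrt{z-t_j}$ at the vertices, and from $1/z$ at the two points $q_\pm$ lying over $\infty$.

\begin{lemma}\label{topology}
The surface $\Sigma$ is the connected sum of $k$ projective planes.
\end{lemma}

\begin{proof}
Counting cells, $\chi(\Sigma)=4-2(k+2)+(k+2)=2-k$. An orientation of $\Sigma$ would induce opposite orientations of $\HH$ on any two copies sharing an edge. Since $A$, $B$ and $C$ are all nonempty, the three copies labelled by the identity, $\gamma_A$ and $\gamma_B=\gamma_A\gamma_C$ pairwise share edges. Hence $\Sigma$ is nonorientable.
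\end{proof}

\subsection{The Weierstrass data}
For $z\in\overline\HH$, let
\begin{equation}\label{X0}
X_0(z):=\left(\cos\alpha\,\Re z,\ \sin\alpha\,\Re\sqrt{z^2-1},\ cM_A(z),\ sM_B(z)\right).
\end{equation}
On $A$, $B$ and $C\setminus\{\infty\}$, exactly one of the last three coordinates is nonzero, namely the third, the fourth and the second, respectively. That coordinate and the first have vanishing normal derivative there. In particular, $\gamma_E$ fixes $X_0(z)$ for finite $z\in\overline E$, so the map
\[
X:\Sigma\setminus\{q_+,q_-\}\to\R^4,\qquad X(z,\gamma):=\gamma X_0(z),
\]
is well defined and continuous.

\begin{prop}\label{embedding}
The map $X$ is a proper conformal harmonic embedding.
\end{prop}

\begin{proof}
By Schwarz reflection, $X$ is harmonic across the edges. It is harmonic at the vertices because it is continuous there. On $\HH$ its Weierstrass data $2X_z\,dz$ are
\[
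(\phi_1,\phi_2,\phi_3,\phi_4)=\left(\cos\alpha,\ \frac{z\sin\alpha}{\sqrt{z^2-1}},\ -icf_A',\ -isf_B'\right)dz,
\]
and Proposition \ref{identity} says precisely that $\sum_j\phi_j^2\equiv0$. The form $\phi_1$ vanishes only at the vertices. Each vertex $t_j$ is an endpoint of $A$ or $B$, so by Lemma \ref{comb}(2), $\phi_3$ or $\phi_4$ is nonzero there in the coordinate $\sqrt{z-t_j}$. Hence $X$ is a conformal immersion. It is proper because
\begin{equation}\label{proper}
x_1=x\cos\alpha,\qquad|x_3|\geq cy.
\end{equation}

Suppose that $\gamma X_0(z)=\gamma'X_0(z')$. The first coordinate gives $\Re z=\Re z'$, and the third gives $M_A(z)=M_A(z')$. Since $M_A$ is strictly increasing in $y$, we obtain $z=z'$. It remains to determine the stabilizer of $X_0(z)$ in $\Gamma$. It is trivial for $z\in\HH$, where $M_A$ and $M_B$ are positive. It is generated by $\gamma_E$ for $z\in E$, and it is all of $\Gamma$ at a vertex. In each case $(z,\gamma)\sim(z,\gamma')$, so $X$ is injective.
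\end{proof}

\subsection{The ends}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $S_{k,\theta}$ be the image of $X$. By Lemma \ref{topology} and Proposition \ref{embedding}, it is a complete embedded minimal surface of the stated topological type. Let $q_+$ be the point over $\infty$ in the copies labelled by the identity and $\gamma_C$. On the punctured neighborhood $\{|z|>1\}$ of $q_+$,
\begin{align*}
X&=\left(\cos\alpha\,\Re z,\ \sin\alpha\,\Re\sqrt{z^2-1},\ c\Im f_A,\ s\Im f_B\right)\\
&=x\,(\cos\alpha,\sin\alpha,0,0)+y\,(0,0,c,s)+u(1/z),
\end{align*}
where $u$ is harmonic near $0$ and $u(0)=0$. This is an embedded planar end asymptotic to $P_+$. The other end is its image under $\gamma_A$, and is asymptotic to $P_-$. The Gauss--Bonnet formula gives the total curvature $2\pi\chi(S_{k,\theta})-4\pi=-2\pi(k+2)$.

The cosines of the principal angles between $P_+$ and $P_-$ are $|\cos2\alpha|$ and $|\cos2\theta|$. They are invariant under similarities, so each similarity class arises from at most four values of $\theta$.
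\end{proof}

\begin{Ex}\label{examples}
Formula \eqref{X0} also makes sense for $k=0$, where $A=(-1,1)$, $B=\emptyset$ and $\sin\alpha=c$. Then $(x_1+ix_4,x_2+ix_3)=(sz,c\sqrt{z^2-1})$ is a conic, which is the Lagrangian catenoid when $\theta=\frac\pi4$. Our surfaces thus continue the family $\mathcal{DC}_a$.

For $k=1$ we have $F=\frac\pi8\left(c^2(1+t_1)^2+s^2(1-t_1)^2\right)$. Hence $t_1=-\cos2\theta$ and $\sin\alpha=cs$, and
\[
M_A=\Im\sqrt{(z+1)(z-t_1)},\qquad M_B=\Im\sqrt{(z-t_1)(z-1)}.
\]
\end{Ex}

By the Li--Yau inequality \cite{LiY}, a closed immersed surface with a double point has Willmore energy $\int|H|^2dA\geq8\pi$. Equality is impossible for Willmore tori in $\R^4$ \cite{LS}. Bryant's inversion argument \cite{Br} gives the opposite conclusion for all nonorientable surfaces.

\begin{cor}
Every closed nonorientable surface admits a Willmore immersion into $\R^4$ with exactly one double point and energy $8\pi$.
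\end{cor}

\begin{proof}
Choose $p\notin S_{k,\theta}$ and set $Y=(X-p)/|X-p|^2$. Let $\zeta=1/z$ near $q_\pm$. By the expansion above, $|\zeta|^2(X-p)$ is smooth and vanishes at $\zeta=0$ with injective differential, while $|\zeta|^2|X-p|^2$ is smooth and equals $1$ there. Hence $Y$ extends to an immersion of $\Sigma$ whose only double point is $Y(q_\pm)=0$. It is Willmore by conformal invariance. The invariance of $(|H|^2-K)dA$ shows that its energy is $2\pi\chi(\Sigma)+2\pi(k+2)=8\pi$.
\end{proof}

\section{Convergence to Scherk's Surface}\label{limit}

In this section $\theta$ is fixed, $E$ stands for either $A$ or $B$, and $K$ denotes a constant depending only on $\theta$, with any further dependence shown by a subscript. Set
\[
N=\left\lceil\frac k2\right\rceil,\qquad\lambda=\frac2{\pi N}.
\]
We first determine $F_k$ to leading order. The same estimate will show that the minimizing partition is almost periodic in most places.

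\subsection{The periodic partition}
Let $A^*=\{x\in\R\ |\ |\cos x|>c\}$ and $B^*=\{x\in\R\ |\ |\sin x|>s\}$. Their components alternate and have lengths $2\theta$ and $\pi-2\theta$. Let $G(\zeta)=\log|\zeta+\sqrt{\zeta^2-1}|$ be the Green function of $\C\setminus[-1,1]$, and put
\[
M_A^*(z)=G\left(\frac{\cos z}c\right),\qquad M_B^*(z)=G\left(\frac{\sin z}s\right).
\]
The function $M_E^*$ is even in $y$, vanishes on $\R\setminus E^*$, and is positive and harmonic elsewhere. Writing $M_E^*=\Im f_E^*$ in $\HH$, we have
\begin{equation}\label{conf}
c^2(f_A^{*\prime})^2+s^2(f_B^{*\prime})^2=\frac{c^2\sin^2z}{\sin^2z-s^2}-\frac{s^2\cos^2z}{\sin^2z-s^2}=1.
\end{equation}
Since $\cosh2G(\zeta)=|\zeta|^2+|\zeta^2-1|$, we also have
\begin{align*}
c^2\cosh2M_A^*&=|\cos z|^2+|\sin(z-\theta)\sin(z+\theta)|,\\
s^2\cosh2M_B^*&=|\sin z|^2+|\sin(z-\theta)\sin(z+\theta)|.
\end{align*}
Both expressions increase strictly to infinity with $y\geq0$, and their difference is $\cos2x$. Thus $X_0^*=(x,0,cM_A^*,sM_B^*)$ maps $\overline\HH$ bijectively onto the part of \eqref{scherk} where $x_3,x_4\geq0$. As in Section \ref{exist}, its four images under $\Gamma$ form a conformal embedding onto \eqref{scherk}.

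The function $M_E^*-y$ is bounded, harmonic and $\pi$-periodic in $\HH$. Hence it equals $\kappa_E(e^{2iz})$, where $\kappa_E\geq0$ is harmonic in the unit disk and continuous on its closure. Letting $y\to\infty$ gives $\kappa_A(0)=-\log c$ and $\kappa_B(0)=-\log s$. On the arc corresponding to $E^*$ the radial derivative of $\kappa_E$ is $\frac12$, and on the complementary arc $\kappa_E=0$. By Green's formula, $\kappa_E$ has Dirichlet energy $\pi\kappa_E(0)$. We also claim that
\begin{equation}\label{diameter}
c^2\kappa_A+s^2\kappa_B\geq h\qquad\text{on the real diameter of the disk}.
\end{equation}
Indeed, on the lines $x=0$ and $x=\frac\pi2$ we have $\partial_xM_E^*=0$ by symmetry. Then \eqref{conf} and the Cauchy--Schwarz inequality give $c^2\partial_yM_A^*+s^2\partial_yM_B^*\leq1$. So $c^2M_A^*+s^2M_B^*-y$ decreases along these lines to its limit $h$.

\subsection{Asymptotics of the minimizing partition}

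\begin{lemma}\label{upper}
We have $F_k\leq2h\lambda$.
\end{lemma}

\begin{proof}
Pull back $A^*$ and $B^*$ to $(-1,1)$ by the map $z\mapsto(z+1)/\lambda-\theta$. The resulting partition $(A',B')$ has $2N\leq k+1$ intervals and begins with an interval of $A'$, so it comes from a point of $\Delta_k$. By the maximum principle, $M_{E'}(z)\leq\lambda M_E^*((z+1)/\lambda-\theta)$. Integrating over the $N$ periods contained in $(-1,1)$ gives $T(E')\leq2\lambda\kappa_E(0)$.
\end{proof}

Let $I_j=(t_j,t_{j+1})$ be the intervals of the minimizing partition. Set $\ell_j=2\theta$ for even $j$ and $\ell_j=\pi-2\theta$ for odd $j$.

\begin{lemma}\label{lower}
As $k\to\infty$, we have $F_k/\lambda\to2h$ and $\sum_{j=0}^k\big||I_j|-\ell_j\lambda\big|\to0$.
\end{lemma}

\begin{proof}
We transplant $\kappa_E$ to the given partition and use it as a test function in Lemma \ref{energy}(1).

Under $\omega=e^{i\pi z}$, the sets $A$ and $B$ each become a union of $N$ arcs of the unit circle, where $I_0$ and $I_k$ are joined into one arc if $k$ is even. Let $\mu$ be the harmonic measure of the arcs of $A$, and let $\tilde\mu$ be a harmonic conjugate. The function $r=\exp(i\pi(\mu+i\tilde\mu))$ maps the disk into $\HH$, and is negative on the arcs of $A$ and positive on those of $B$. By reflection it is rational, with simple zeros and poles alternating at the $2N$ endpoints. So it has degree $N$.

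Let $\sigma$ be a M\"obius map from $\HH$ onto the disk that takes the negative axis to the arc $\{|\arg|<2\theta\}$. As $\rho$ runs through $(0,\infty)$, the point $\sigma(\rho r(0))$ travels between $e^{2i\theta}$ and $e^{-2i\theta}$. We may therefore choose $\rho$ so that $\omega_0:=\sigma(\rho r(0))$ is real. Define
\[
W(z)=\sigma(\rho\,r(e^{i\pi z})),\qquad V_E=\kappa_E\circ W.
\]
Then $V_E$ is harmonic in $\HH$, satisfies $0\leq V_E\leq K$, and vanishes on $(-1,1)\setminus E$. The mean value property and conformal invariance give
\begin{equation}\label{V1}
\int_{-1}^1V_E\,dx=2\kappa_E(\omega_0),\qquad\int_{(-1,1)\times(0,\infty)}|\nabla V_E|^2=\pi N\kappa_E(0).
\end{equation}
Moreover, $W$ maps each $I_j$ injectively into an arc of length $2\ell_j$. Hence, for $I_j\subset E$,
\begin{equation}\label{V2}
-\partial_yV_E=\tfrac12|W'|\ \text{ on }I_j,\qquad\int_{I_j}\tfrac12|W'|\,dx\leq\ell_j.
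\end{equation}

Fix small numbers $\eta,\delta,\varepsilon>0$. Let $0\leq\chi\leq1$ be smooth, with compact support in $(-1,1)\times[0,\infty)$, and equal to $1$ on $[-1+\eta,1-\eta]\times[0,2]$. Let $0\leq\psi\leq1$ be smooth, with compact support in $(0,1)\times[0,1)$, and with $\int_0^1\psi(x)\,dx\geq1-\delta$. Call $I_j$ \emph{long} if $(1-2\delta)|I_j|\geq\ell_j\lambda$, and let $L$ be the total length of the long intervals.

For each long $I_j\subset E\cap[-1+\eta,1-\eta]$, set $\psi_j(z)=\psi((z-t_j)/|I_j|)$, and let $\Psi_E$ be the sum of these functions. Their supports are disjoint and lie in $\{\chi=1\}$. By \eqref{V2},
\[
\int_\R\psi_j\,dx-\lambda D(\chi V_E,\psi_j)\geq(1-\delta)|I_j|-\ell_j\lambda\geq\delta|I_j|.
\]
From \eqref{V1}, the relation $\pi N\lambda=2$, and the scale invariance of $D$, we obtain
\begin{gather*}
\int_\R\chi V_E\,dx\geq2\kappa_E(\omega_0)-K\eta,\\
\lambda D(\chi V_E)\leq2\kappa_E(0)+K_\eta\sqrt\lambda,\qquad\lambda D(\Psi_E)\leq K_\delta.
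\end{gather*}
Since $\pi|I_j|^2/8\leq T(E)\leq K\lambda$ for $I_j\subset E$, we have $\max_j|I_j|\to0$. So the long intervals not contained in $[-1+\eta,1-\eta]$ have total length at most $2\eta+o(1)$.

Now apply Lemma \ref{energy}(1) to $w=\lambda(\chi V_E+\varepsilon\Psi_E)$. Adding the two inequalities with weights $c^2$ and $s^2$, and using \eqref{diameter}, we find
\[
\frac{F_k}\lambda\geq2h-K\eta+2\varepsilon\delta\min(c^2,s^2)\,(L-2\eta)-K_\delta\varepsilon^2-o(1).
\]
Let $k\to\infty$, then $\eta\to0$, and then $\varepsilon\to0$. In view of Lemma \ref{upper}, this shows both that $F_k/\lambda\to2h$ and that $L\to0$ for each fixed $\delta$.

Finally, $\sum_j(|I_j|-\ell_j\lambda)_+\leq L+4\delta$, so this sum tends to zero. Since $\sum_j(|I_j|-\ell_j\lambda)=O(\lambda)$, the second assertion follows.
\end{proof}

\subsection{The blow-up limit}

\begin{proof}[Proof of Theorem \ref{T2}]
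The asymptotic formula for $\alpha$ follows from \eqref{alpha} and Lemma \ref{lower}. Since $T(E)\to0$, the Poisson integrals $v_E$ tend to zero uniformly on $\{y\geq\eta\}$ for every $\eta>0$. As $M_E$ increases with $y$, they tend to zero uniformly on $\overline\HH$. Thus $X_0\to(x,0,cy,sy)$ locally uniformly on $\overline\HH$ and smoothly on $\HH$, which proves the convergence to the two planes.

Consider the functions $M_A+M_B$ and $\sum_j\big|1-\ell_j\lambda/|I_j|\big|\,\mathbf 1_{I_j}$ on $\R$. Their $L^1$ norms are $O(\lambda)$ and $o(1)$, by Lemmas \ref{upper} and \ref{lower}. The Hardy--Littlewood maximal inequality provides $\xi_k\in[-\frac12,\frac12]$ such that their averages over all intervals centered at $\xi_k$ are uniformly $O(\lambda)$ and $o(1)$, respectively.

Fix $R>0$. For large $k$, the second bound excludes intervals $I_j$ of length at least $2\pi\lambda$ that meet $(\xi_k-R\lambda,\xi_k+R\lambda)$, since the second function is at least $\frac12$ on such an interval. It then gives $|I_j|=(\ell_j+o(1))\lambda$ for all $I_j$ meeting this set. Move $\xi_k$ by $O(\lambda)$ to the midpoint of a component of $A$. The sets $(E-\xi_k)/\lambda$ now converge to $E^*$, endpoint by endpoint.

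Set $\widetilde M_E(z)=M_E(\xi_k+\lambda z)/\lambda$. The first bound and the Poisson formula give $0\leq\widetilde M_E(iy)-y\leq K$ for $y\geq1$. By Harnack's inequality, $\widetilde M_E-y\leq K$ on $\{y\geq\max(1,|x|)\}$. Monotonicity in $y$ then gives $\widetilde M_E\leq K+|z|$ everywhere. As in Lemma \ref{continuous}, every subsequence has a further subsequence converging away from the endpoints of $E^*$, to a function $M$ that vanishes on $\R\setminus\overline{E^*}$ and is harmonic outside $\R\setminus E^*$.

The function $|M-M_E^*|$ is locally bounded and subharmonic away from a discrete set, so it extends subharmonically to $\C$. It is bounded on $\{|y|\geq|x|\}$ and grows at most linearly. By the Phragm\'en--Lindel\"of principle in the two remaining sectors, it is bounded. It is therefore constant, and the constant is zero. Hence $\widetilde M_E\to M_E^*$.

Let $p_k=(\xi_k\cos\alpha,0,0,0)$. Near $[-\frac34,\frac34]$ we have $|\Re\sqrt{z^2-1}|\leq Ky$. Since $\alpha\to0$, it follows that
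\[
\lambda^{-1}\big(X_0(\xi_k+\lambda z)-p_k\big)\to X_0^*(z).
\]
In the charts of Section \ref{exist}, including those at the vertices, the rescaled maps are harmonic and locally uniformly bounded, so they converge smoothly. By \eqref{proper}, the preimage of a bounded set has uniformly bounded $z$. As the limit map is an embedding, $\lambda^{-1}(S_{k,\theta}-p_k)$ converges smoothly with multiplicity one to \eqref{scherk}. Since $\pi k\lambda/4\to1$, the theorem follows.
\end{proof}

\section{A Nonperiodic Example of Infinite Genus}\label{infinite}

We now blow up at the first vertex. Keep the notation of Section \ref{limit}, and let
\[
\widehat X_k(z)=\lambda^{-1}\big(X_0(-1+\lambda z)-X_0(-1)\big),\qquad\widehat S_k=\lambda^{-1}\big(S_{k,\theta}-X_0(-1)\big).
\]
By Lemma \ref{lower}, the first two coordinates of $\widehat X_k$ converge locally uniformly on $\overline\HH$ to
\begin{equation}\label{tip}
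\big(\Re z,\ -\beta\Re\sqrt{-z}\big),\qquad\beta:=\sqrt{8h/\pi}>0,
\end{equation}
where the square root is the principal one. The relations \eqref{proper} also hold for $\widehat X_k$.

We use Allard's compactness and regularity theorems \cite{Al}, together with two further facts.
\begin{itemize}
\item[(a)] A stationary integral two-dimensional cone is the cone over a finite union of geodesic arcs with integer multiplicities \cite{AA}.
\item[(b)] A varifold limit of stationary integral varifolds that are cycles modulo $2$ is again a cycle modulo $2$ \cite{Wh}.
\end{itemize}

\begin{lemma}\label{smooth}
A subsequence of $\widehat S_k$ converges smoothly, with multiplicity one, to a properly embedded minimal surface $S_\infty$ with density two at infinity. It contains the parabola $\Pi=\{\beta^2x_1+x_2^2=0,\ x_3=x_4=0\}$.
\end{lemma}

\begin{proof}
All area ratios of $\widehat S_k$ are at most $2$. Hence a subsequence converges to a stationary integral varifold $V$ with the same bound, and the supports converge locally in Hausdorff distance. By \eqref{tip}, the images of the negative real axis converge to $\Pi$, so $\Pi\subset\operatorname{spt}V$. By \eqref{proper}, a point of $\operatorname{spt}V$ with $x_3=0$ is a limit of points whose parameters $z$ tend to a real number. Thus $\operatorname{spt}V$ meets the $x_1x_2$-plane in a subset of the union of $\Pi$ and the $x_1$-axis.

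It follows that $V$ is not a cone about any point. Otherwise, by (a), its support would be a finite union of convex planar sectors. One of them would contain three points of $\Pi$, and hence an open subset of the $x_1x_2$-plane. By the equality case of the monotonicity formula, $V$ therefore has density less than $2$ everywhere.

Consider a tangent cone of $V$, at a point or at infinity, whose density is less than $2$. By (a) and (b), an even number of arcs, counted with multiplicity, issue from each point of its link. Half of this number is the density along the corresponding ray, which is less than $2$. So the number is two. By stationarity, the link is a disjoint union of great circles of multiplicity one, and the density bound leaves only one circle. The cone is thus a plane of multiplicity one.

Consequently $V$ has density one on its support, and Allard's theorem gives smooth convergence with multiplicity one. If the density at infinity were less than $2$, it would equal $1$ by the previous paragraph. Then $V$ would be a plane, which is a cone.
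\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We first show that, along a subsequence, the maps $\widehat X_k$ are locally uniformly bounded. Each point of $S_\infty$ is a subsequential limit of points $\gamma\widehat X_k(z_k)$ with $\gamma\in\Gamma$ and $z_k\to z_0\in\overline\HH$. Suppose that $z_0$ were always real. By \eqref{tip}, we would have $\beta^2x_1+x_2^2=0$ on $S_\infty\cap\{x_1<0\}$. Taking the Laplacian gives $\nabla x_2=0$ there, which is false along $\Pi$. So $z_0\in\HH$ for some point. Harnack's inequality and monotonicity in $y$ now bound the last two coordinates of $\widehat X_k$ on compact subsets of $\overline\HH$.

Passing to a further subsequence, we may assume that $(t_j+1)/\lambda\to\tau_j\in[0,\infty]$ for every $j$, with $\tau_0=0$. The vertices are mapped to the $x_1$-axis, and the tangent planes there are orthogonal to this axis because $\phi_1$ vanishes. By Lemma \ref{smooth}, vertices in a bounded region therefore stay a definite distance apart. Hence the finite $\tau_j$ are strictly increasing and have no finite accumulation point.

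Suppose that $\tau_j<\infty=\tau_{j+1}$, and let $E$ be the set containing $I_j$. The rescaled functions $M_E$ would subconverge to a harmonic function $M\geq|y|$ on $\C\setminus(-\infty,\tau_j]$. Harnack's inequality in the half-plane with coordinate $\sqrt{z-\tau_j}$ gives $M(\tau_j+iy)=O(\sqrt y)$ as $y\to\infty$, a contradiction. Thus all $\tau_j$ are finite, and $\tau_j\to\infty$.

Let $\Sigma_\infty$ be obtained by gluing four copies of $\overline\HH$ as in Section \ref{exist}, with $C=(-\infty,0)$ and with the intervals $(\tau_j,\tau_{j+1})$ belonging alternately to $A$ and $B$. Being harmonic and locally uniformly bounded, the rescaled embeddings subconverge to a harmonic map $\Sigma_\infty\to S_\infty$. It is proper and onto by \eqref{proper}. By the strong maximum principle, the limit of the rescaled $M_E$ is still strictly increasing in $y$ and positive on the intervals of $E$. The argument of Proposition \ref{embedding} then shows that the map is injective, and hence a homeomorphism.

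For $\tau_m<R<\tau_{m+1}$ with $m\geq1$, the region $\{|z|\leq R\}$ of $\Sigma_\infty$ is nonorientable, as in Lemma \ref{topology}. It has connected boundary and Euler characteristic $4-2(m+2)+(m+1)=1-m$, and its complement is connected. So $S_\infty$ is connected and nonorientable, with infinite genus and one end.

It remains to consider the symmetries. Let $Z\subset S_\infty$ be the part lying over $[0,\infty)$. The function $x_1$ is nonnegative and proper on $Z$. The complement $S_\infty\setminus Z$ consists of two open disks, so every noncontractible loop meets $Z$. Suppose that a symmetry $g$ of $S_\infty$ has no fixed point in $\R^4$. Then there is a vector $a\neq0$ such that $g^n(p)=na+O(1)$ for $n\in\mathbb Z$, uniformly for $p$ in a compact set. Applying $g^n$ to a fixed noncontractible loop, we find points $na+O(1)$ in $Z$ for all $n\in\mathbb Z$. Since $x_1\geq0$ on $Z$, the first component of $a$ vanishes. Since $x_1$ is proper on $Z$, it follows that $a=0$, a contradiction.
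\end{proof}

\end{document}
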